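\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{parskip}
\usepackage[colorlinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\numberwithin{equation}{section}
\newcommand{\OPT}{\text{\normalfont\scshape Opt}}
\newcommand{\ALG}{\text{\normalfont\scshape Alg}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\epsilon}
\newcommand{\key}{\operatorname{key}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cU}{\mathcal{U}}

\title{Tight Information-Theoretic Bounds\\ for Randomized Online Set Cover}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every fixed $\eps>0$ and all $\log^{2+\eps}n\le m\le 2^n$, the optimal competitive ratio of randomized online set cover is $\Theta\bigl(\log m\cdot\log\frac{2n}{\log m}\bigr)$, with no restriction on running time. The exponent $2$ is best possible. We also give tight bounds when the set system is known in advance, and an optimal $O(\sqrt m)$-competitive algorithm.
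\end{abstract}

\section{Introduction}

An instance of Set Cover consists of $n$ elements and $m$ sets, and asks for as few sets as possible that together contain every element. The greedy algorithm is a $(1+\ln n)$-approximation \cite{Chv79}, and improving the leading term is $\mathsf{NP}$-hard \cite{Fei98,DS14}.

In the online problem, elements are requested one at a time, in a sequence fixed by an oblivious adversary. The algorithm must keep all requests covered, and it cannot return a set it has bought. There are two standard models. In the \emph{unknown-instance model}, at most $n$ elements are requested, and the algorithm learns which sets contain an element when that element arrives. In the \emph{known-instance model}, the algorithm is given a set system on $n$ elements, of which an unknown subset is requested. Let $R^{\mathrm{unk}}(m,n)$ and $R^{\mathrm{kn}}(m,n)$ be the best competitive ratios of randomized algorithms in the two models.\footnote{Algorithms know $m$ and $n$ and have unlimited computation. Sets have unit cost and are indexed by $[m]$. They may be empty or equal, so instances can be padded. Repeated requests are not counted in $n$.}

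Alon, Awerbuch, Azar, Buchbinder and Naor \cite{AAABN09} gave a deterministic $O(\log m\log n)$-competitive algorithm for known instances, and randomization achieves this ratio for unknown instances \cite{BN09}. The deterministic lower bound of \cite{AAABN09} is smaller by a factor of $\log\log m+\log\log n$. For polynomial time algorithms, Feige and Korman \cite{Kor04} obtained $\Omega(\log m\log n)$ assuming $\mathsf{NP}\not\subseteq\mathsf{BPP}$. Unconditional randomized lower bounds beyond $\Omega(\log m)$ are recent. Doron-Arad and Naor \cite{DN26} proved $\Omega(\sqrt m)$ for $n=2^m-1$, nearly matching the $\tilde O(\sqrt m)$ upper bound of \cite{Kor04}. Levin \cite{Lev26} then proved
\[
R^{\mathrm{unk}}(m,n)=\Omega\left(\frac{\log m\log n}{\log\log m+\log\log n}\right)\qquad\text{for }\log^2n\le m\le2^n .
\]
We determine the ratio up to a constant factor, in both models.

\begin{theorem}\label{thm:main}
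Fix $\eps>0$. For all integers $m,n\ge2$ with $m\ge(\log n)^{2+\eps}$,
\begin{align*}
R^{\mathrm{unk}}(m,n)&=\Theta\left(\log m\cdot\log\frac{2n}{\log m}\right)&&\text{if }m\le2^n,\\
R^{\mathrm{kn}}(m,n)&=\Theta\left(\log m\cdot\log\frac{2n}{\log^2m}\right)&&\text{if }m\le2^{\sqrt n},
\end{align*}
where the implied constants depend only on $\eps$.
\end{theorem}

In particular, both ratios are $\Theta(\log m\log n)$ for $(\log n)^{2+\eps}\le m\le2^{n^{1/2-\eps}}$. In this range the algorithm of \cite{AAABN09} is optimal up to a constant, even among randomized algorithms with unlimited computation. Our upper bounds come from the following theorem, which also explains the exponent $2$.

\begin{theorem}\label{thm:upper}
Both ratios are $O(\sqrt m)$. Moreover, let $m\ge2$ and put $\kappa=\log(2n/\log^\alpha m)$, with $\alpha=1$ for unknown instances and $\alpha=2$ for known instances. If $\kappa\ge1$, the ratio is $O\bigl(\kappa\log(2+m/\kappa^2)\bigr)$.
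\end{theorem}

The first bound matches \cite{DN26}. Together with the lower bound $\Omega(\min\{\sqrt m,\log n\})$ given by the inner instance of \cite[Lemma 3.1]{Lev26}, it shows that the ratio is $\Theta(\sqrt m)$ whenever $m=O(\log^2n)$. The second bound is $o(\log m\log n)$ when $m=(\log n)^{2+o(1)}$, so Theorem~\ref{thm:main} cannot be extended to such $m$. One narrow range remains open: if $m=(\log n)^{2+o(1)}$ and $m/\log^2n\to\infty$, the upper and lower bounds differ by a factor of order $\log(m/\log^2n)$.

\section{Overview of the Construction}

We follow the inner/outer framework of \cite{Lev26}. The inner instance there has $\Theta(k^2)$ sets, $2^{O(k)}$ elements and ratio $\Omega(k)$. Amplifying it $r$ times multiplies both the ratio and $\log m$ by about $r$, which leaves the ratio a factor of $\log k$ short of $k\log m$. Our main task, carried out in Section~\ref{sec:inner}, is to build an inner instance with $k^{2+\eps}$ sets, $2^{O(k)}$ elements and ratio $\Omega(k\log k)$.

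Levin's inner instance hides a path in a colored tree. Each step of the path costs the optimum one color and the algorithm $\Omega(k)$ colors. We hide a word over an alphabet of size $2^d$, with $d=\Theta(\log k)$, and reveal it one \emph{bit} at a time. The optimum will pay $O(1)$ per symbol and the algorithm $\Omega(k)$ per bit. Using Levin's tree with arity $2^d$ would achieve this, but with $2^{\Theta(kd)}$ elements.

To save elements, we hash the word into several slightly shorter \emph{streams}, hash each of those again, and continue for $O(\log d)$ levels. Colored trees are attached only to the final streams. These streams advance slowly, so we can make their colors expensive in total without hurting the optimum. It then suffices to test subtrees of size $k/d$, and there are only $2^{O(k)}$ of those.

Other sets represent guesses for the next few symbols of a stream, and the requests tie guesses at consecutive levels together. When a revealed bit refutes a guess about the hidden word, the purchases supporting that guess should become useless. The difficulty is that hashing loses information, so one purchase might support many refuted guesses. We rule this out with an expansion argument (Lemma~\ref{lem:private}).

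In Section~\ref{sec:amplify} we modify Levin's amplification so that it keeps the whole universe small, as the known-instance model requires. Section~\ref{sec:upper} gives the algorithms, and Section~\ref{sec:proof} sets the parameters. Logarithms are binary unless a base is shown.

\section{The Inner Instance}\label{sec:inner}

This section proves the following lemma.

\begin{lemma}\label{lem:inner}
For every $\eps>0$ there is $C\ge2$ with the following property. For every integer $k\ge C$ there are a set system with at most $k^{2+\eps}$ sets and at most $2^{Ck}$ elements, an integer $L\ge1$, and a distribution over request sequences such that $|\OPT|\le L$ always, while every deterministic algorithm has $\E|\ALG|\ge Lk\log k/C$.
\end{lemma}

We first build an instance with weighted sets, and remove the weights at the end.

\subsection{The Construction}

\paragraph{Parameters.} Fix the constants
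\[
J=1+\lceil12/\eps\rceil,\quad \eta=\frac1{30J^2},\quad \gamma=1+\frac1{4J},\quad s_0=\frac{2J^2(J+2)}{\eta},\quad s=s_0^J,\quad \beta=\frac{\gamma^2}{s},\quad\rho=\frac\beta2 .
\]
Note that $\gamma^3\le1+1/J$. Implied constants in this section depend on $J$. Let $d$ be a sufficiently large multiple of $2J$, and put
\[
q=2^d,\qquad k=q^{J-1},\qquad D=q^{1-1/(2J)},\qquad h=\lceil\log_\gamma d\rceil,\qquad N=k(J+1)^h .
\]
These values of $k$ form a geometric progression, so it is enough to prove the lemma for them. We will often use that $D^J=k\sqrt q$, and that $c^h=d^{O(1)}=q^{o(1)}$ for every constant $c\ge1$.

A \emph{seed} is a member of $\Sigma=[s_0]^J$, with coordinates indexed modulo $J$. A \emph{stream} of \emph{level} $\ell\in\{0,\dots,h\}$ is a sequence $\sigma\in\Sigma^\ell$. Words are over $[q]$, and we view them as vertices of the $q$-ary tree. We write $u_{\le p}$ for the prefix of length $p$, and read positions $\le0$ of any word as the symbol $1$.

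\paragraph{Bushes.} A \emph{bush} with \emph{base} $p\in\{0,\dots,N-1\}$ is a finite subtree whose root has length $p+J+1$. For a word $u$ longer than $p$, let $\key_p(u)$ consist of the length $|u|$ and the last $2^j$ symbols of $u$, where $2^j$ is the least power of two that is at least $|u|-p$. Keys in a bush are taken with respect to its base.

The \emph{type} of a bush with $r$ vertices consists of its base, the last $2J+2+r$ symbols of its root, and its shape below the root. The type determines the keys of all vertices of the bush and of their children. There are at most $\binom{qr}{r-1}\le(3q)^r$ shapes, and $N\le q^J$. Hence the number of lists of at most $c$ types with total size $r$ is at most
\begin{equation}\label{eq:types}
2^r\,q^{(3J+2)c+r}(3q)^r\le q^{4Jc+3r}.
\end{equation}

We fix three objects, whose existence is proved at the end of the section. Part~(a) is a lossless expander, part~(b) adapts the coloring of \cite{Lev26}, and part~(c) plays the role of the partition systems of \cite{LY94,Fei98}.

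\begin{lemma}\label{lem:objects}
The following objects exist.
\begin{enumerate}
\item[(a)] Functions $H_1,\dots,H_{s_0}:[q]^{J+1}\to[q]$ such that $\E_{a\in[s_0]}|H_a(X)|\ge(1-\eta/J)|X|$ whenever $|X|\le D$.
\item[(b)] A coloring $\chi$ of the keys with $k^2q^{11}$ colors such that, if $c$ bushes have $r$ vertices in total, all with distinct keys, and $4Jc\le r\le k^2q$, then these keys receive at least $r/2$ colors.
\item[(c)] A family $\mathcal L$ of $2^{O(k)}$ subsets of $\mathcal N=\bigcup_{\ell=1}^h\Sigma^\ell\times[q]^J$ such that, for all disjoint $P,Q\subseteq\mathcal N$ with
\[
\sum_{(\sigma,y)\in P}|\sigma|\le4Jk\qquad\text{and}\qquad\sum_{(\sigma,y)\in Q}\rho^{|\sigma|}\le k,
\]
some $\Lambda\in\mathcal L$ contains $P$ and is disjoint from $Q$.
\end{enumerate}
\end{lemma}

\paragraph{Streams.} Let $\phi(i)=i+\lfloor i/J\rfloor$ and $\psi(p)=\max\{i:\phi(i)\le p\}$. Every value of $\psi$ has one or two preimages, and
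\[
\phi(i+J)=\phi(i)+J+1,\qquad\psi(p+J+1)=\psi(p)+J .
\]
For a seed $\tau$ and a word $u$, define the word $F_\tau(u)$ of length $\psi(|u|)$ by
\[
F_\tau(u)_i=H_{\tau_i}\bigl(u_{\phi(i)-J},\dots,u_{\phi(i)}\bigr).
\]
Like a tree code \cite{Sch96}, $F_\tau$ maps prefixes to prefixes.

The adversary draws a uniform word $x\in[q]^{2N}$. Let $z_1,z_2,\dots$ be its bits, $d$ per symbol. Set $x^\emptyset=x$ and $x^{\sigma\tau}=F_\tau(x^\sigma)$. At level $\ell$, the word $x^\sigma$ has length $2N_\ell$, where
\[
N_\ell=N\bigl(J/(J+1)\bigr)^\ell\le N\gamma^{-3\ell}.
\]
Requests come in rounds $t=0,\dots,Nd-1$, and those of round $t$ depend only on $z_1,\dots,z_t$. The \emph{current base} of level $\ell$ is $p_\ell(t)$, where $p_0(t)=\lfloor t/d\rfloor$ and $p_{\ell+1}(t)=\psi(p_\ell(t))$. In round $t$, the revealed bits determine each $x^\sigma$ up to its current base. We have $p_\ell(t)<N_\ell$, and each base of level $\ell$ is current for an interval of at most $2^\ell d$ rounds.

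A \emph{window} of stream $\sigma$ with base $p<N_{|\sigma|}$ is a word $x^\sigma_{\le p}\,y$ with $y\in[q]^{J+1}$. Windows of different streams are regarded as distinct, and a window is \emph{current} if its base is. Deleting the last symbol of a window gives its \emph{label}. If $v$ is a window of $\sigma$ with base $p$, then $F_\tau(v)$ is a label of $\sigma\tau$ with base $\psi(p)$. In each round we identify the current labels of positive level with $\mathcal N$, by recording the stream and the last $J$ symbols.

For $b\in\{0,1\}$, let $Y_t^b$ be the set of current level-$0$ windows whose first $t+1$ bits are $z_1,\dots,z_t,b$. Put $Y_t=Y_t^0\cup Y_t^1$.

\paragraph{Sets.} There are two kinds of sets. Their names do not depend on $x$.
\begin{itemize}
\item A \emph{window set} $(\sigma,p,y,g)$ stands for the window $x^\sigma_{\le p}\,y$ and carries a \emph{tag} $g\in\{0,1\}^d$. Its weight is $\beta^\ell$, where $\ell=|\sigma|$. Let $t_0$ be the first round with $p_\ell(t_0)=p$. The set is \emph{live} in round $t$ if $p_\ell(t)=p$, and $g_j=z_{t_0+j2^\ell}$ for all $j\ge1$ with $t_0+j2^\ell\le t$.
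\item A \emph{color set} $(\sigma,c)$ consists of a stream of level $h$ and a color. Its weight is $\beta^h$.
\end{itemize}
There are $k^2q^{11+o(1)}$ sets in all. We write $w(A)$ for the weight of a collection $A$.

\paragraph{Elements.} In round $t$ the adversary requests, in a fixed order, all elements $e_t(\Lambda,Z)$. Here $\Lambda\in\mathcal L$, and $Z$ is a possibly empty collection of bushes of total size at most $k/d$, rooted at distinct current windows of level $h$. Given $\Lambda$ and $Z$, a current window $v$ of stream $\sigma$ is
\begin{itemize}
\item \emph{exposed} if $v\in Y_t$, or if $|\sigma|\ge1$ and the label of $v$ is in $\Lambda$;
\item \emph{excused} if $|\sigma|<h$ and the label $F_\tau(v)$ of stream $\sigma\tau$ is in $\Lambda$ for some $\tau$, or if $|\sigma|=h$ and $v$ is the root of a bush in $Z$.
\end{itemize}
The element $e_t(\Lambda,Z)$ belongs to exactly the following sets:
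\begin{enumerate}
\item every live window set whose window is exposed and not excused;
\item the color set $(\sigma,\chi(\key_p(u)))$, for every bush $K\in Z$ with stream $\sigma$ and base $p$, and every $u\notin K$ whose parent is in $K$.
\end{enumerate}

We identify elements that belong to the same sets, and take as the universe all elements that can occur for some $x$. An element is determined by $t$, $\Lambda$, the streams and types of the bushes in $Z$, and $d^{O(1)}$ further bits. These further bits are the last $J$ symbols up to the current base in every stream, the revealed bits of the current symbol of $x$, and the bits against which tags are checked. By \eqref{eq:types} there are $q^{O(k/d)}$ choices for the streams and types. So the universe has size $2^{O(k)}$.

\subsection{The Analysis}

\begin{observation}\label{obs:opt}
For every $x$, the requests have a cover of weight $O(N)$.
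\end{observation}
\begin{proof}
Call a window of $\sigma$ \emph{true} if it is a prefix of $x^\sigma$. Buy each true window with the tag that keeps it live while it is current. For each $\sigma$ of level $h$, buy the colors of all keys of prefixes of $x^\sigma$. Each prefix has $O(\log N)=O(d)$ keys, and $d\le\gamma^h$. The total weight is therefore
\[
\sum_{\ell=0}^h\gamma^{2\ell}N_\ell+O(d\gamma^{2h}N_h)=O(N).
\]
Consider $e_t(\Lambda,Z)$. The current true window of level $0$ is exposed. If a true window of level $\ell<h$ is excused, then a true window of level $\ell+1$ is exposed. So either some true window is exposed and not excused, and its set covers the element, or some true window is the root of a bush in $Z$. In the second case $x^\sigma$ leaves that bush, because $N_h+J+k/d\le2N_h$. The color of its first prefix outside the bush covers the element.
\end{proof}

To bound the algorithm, we measure how hard it is to find a request that avoids a collection $A$ of sets. Fix $x$. Say that $A$ \emph{owns} a window if it contains a corresponding window set, with any tag. For a window $v$ of level $h$, with stream $\sigma$ and base $p$, let $K_A(v)$ be the largest bush rooted at $v$ whose words have length at most $2N_h$ and whose non-root vertices $u$ all satisfy $(\sigma,\chi(\key_p(u)))\in A$.

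A \emph{certificate} for a set $Y$ of windows is a set $\Pi$ of owned windows such that:
\begin{enumerate}
\item $\Pi$ contains every owned window in $Y$;
\item for each $v\in\Pi$ whose stream $\sigma$ has level less than $h$, there is a seed $\tau$ such that $\Pi$ contains every owned window of stream $\sigma\tau$ with label $F_\tau(v)$.
\end{enumerate}
A window of level $\ell<h$ contributes $\gamma^\ell$ to the \emph{size} of $\Pi$, and a window $v$ of level $h$ contributes $\gamma^h|K_A(v)|$. Let $\Phi_A(Y)$ be the least size of a certificate for $Y$. Taking unions of certificates shows that $\Phi_A$ is subadditive in $Y$. Restricting a certificate to the windows owned by a smaller collection shows that $\Phi_A(Y)$ is nondecreasing in $A$.

Fix a deterministic algorithm, and let $A_t$ be its collection at the end of round $t$. Let $M_t$ be the sum of $\rho^{|\sigma|}$ over the window sets $(\sigma,p,y,g)\in A_t$ that are live in round $t$.

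\begin{lemma}\label{lem:force}
In every round, $M_t>k$ or $\Phi_{A_t}(Y_t)>k$.
\end{lemma}
\begin{proof}
Suppose not, and let $\Pi$ be a certificate for $Y_t$ of size at most $k$. We may assume that all its windows are current. For each $v\in\Pi$ of level less than $h$, choose a seed $\tau$ as in the definition, and let $P$ consist of the resulting labels $F_\tau(v)$. Since $\ell+1\le4J\gamma^\ell$, the levels of these labels sum to at most $4Jk$. Let $Q$ consist of the labels outside $P$ of the live window sets in $A_t$ of positive level. As $M_t\le k$, Lemma~\ref{lem:objects}(c) gives $\Lambda\in\mathcal L$ containing $P$ and disjoint from $Q$.

Let $Z$ consist of the bushes $K_{A_t}(v)$ for $v\in\Pi$ of level $h$. Their total size is at most $k/\gamma^h\le k/d$, so $e_t(\Lambda,Z)$ was requested.

Take a live window set in $A_t$ whose window is exposed. That window lies in $Y_t$ or has its label in $P$. It therefore belongs to $\Pi$, and every window of $\Pi$ is excused. So no window set of $A_t$ covers $e_t(\Lambda,Z)$. No color set of $A_t$ does either, since the bushes of $Z$ are maximal and too small to reach length $2N_h$. This contradicts the feasibility of $A_t$.
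\end{proof}

The bit $z_{t+1}$ refutes the windows in $Y_t^{1-z_{t+1}}$. As in \cite{Lev26}, we charge the algorithm for what it spent on the refuted side.

\begin{lemma}\label{lem:charge}
For every $x$ and every collection $A$,
\[
\sum_{t=0}^{Nd-1}\min\bigl\{k,\Phi_A\bigl(Y_t^{1-z_{t+1}}\bigr)\bigr\}=O(w(A)).
\]
\end{lemma}

The proof needs two facts about the maps $F_\tau$. Fix $p'\ge0$ and a word $y$ of length $\phi(p')$. Let $T$ be the tree of height $J$ whose vertices at depth $i$ are the extensions of $y$ of length $\phi(p'+i)$. The map $F_\tau$ sends a vertex of depth $i$ to an extension of $F_\tau(y)$ by $i$ symbols, and we give such an extension depth $i$ as well. Its last symbol is the hash $H_{\tau_{p'+i}}$ of the last $J+1$ symbols of the vertex. These inputs are distinct for distinct vertices of depth $i$, since $\phi(p'+i)-\phi(p')\le J+1$. For a uniform seed, the indices $\tau_{p'+1},\dots,\tau_{p'+J}$ are independent.

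Call a set $X$ of vertices of depth $j$ \emph{sparse} if every vertex of depth $i\le j$ has at most $D^{j-i}$ descendants in $X$.

\begin{lemma}\label{lem:sparse}
Every sparse set $X\subseteq T$ satisfies $\E_\tau|F_\tau(X)|\ge(1-\eta)|X|$.
\end{lemma}
\begin{proof}
We construct $X=X_0\supseteq X_1\supseteq\dots\supseteq X_j$, where $X_i$ depends only on $\tau_{p'+1},\dots,\tau_{p'+i}$, such that at most $D^{j-i}$ members of $X_i$ share the same first $i$ new output symbols. For $i=0$ this holds by sparsity.

Given $X_{i-1}$, consider a class of members that share their first $i-1$ new output symbols. List the class so that members with the same ancestor at depth $i$ are consecutive, and deal the list cyclically into $D^{j-i}$ piles. Each pile has at most $D$ members, and by sparsity their ancestors at depth $i$ are distinct. Now draw $\tau_{p'+i}$, and keep from each pile one member for each value of the $i$th new output symbol that occurs there. This gives $X_i$ with the required property. By Lemma~\ref{lem:objects}(a), $\E|X_i|\ge(1-\eta/J)\,\E|X_{i-1}|$. The lemma follows because $F_\tau$ is injective on $X_j$.
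\end{proof}

For a set $X$ of vertices, let $\|X\|=\sum_{u\in X}D^{-\operatorname{depth}(u)}$. An \emph{antichain} is a set of words none of which is a prefix of another. Put $\Delta=3^{J+1}/\eta$. The next lemma closes a set under collisions and then applies Hall's theorem, a method familiar from routing in expanders \cite{ALM96}.

\begin{lemma}\label{lem:private}
Let $V\subseteq T$, and for each seed $\tau$ let $B_\tau$ be a set of extensions of $F_\tau(y)$. Suppose that $\|V\|\le\delta$ and $\|B_\tau\|\le\delta$ for all $\tau$. Then there are an antichain $\cC\subseteq T$ and sets $\Gamma(u)\subseteq\Sigma$ of size $(1-3J\eta)s$, for $u\in\cC$, such that:
\begin{enumerate}
\item[(i)] every member of $V$ has a prefix in $\cC$, and $\|\cC\|\le\Delta\delta$;
\item[(ii)] if $\tau\in\Gamma(u)$, then no proper prefix of $F_\tau(u)$ lies in $B_\tau$;
\item[(iii)] if $u\ne u'$ and $\tau\in\Gamma(u)\cap\Gamma(u')$, then $F_\tau(u')$ is not a prefix of $F_\tau(u)$.
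\end{enumerate}
\end{lemma}
\begin{proof}
We grow a set $G\subseteq T$, initially empty. A vertex $v$ of depth $i$ is \emph{eligible} if it has no prefix in $G$ (itself included) and one of the following holds:
\begin{enumerate}
\item[(1)] $v\in V$;
\item[(2)] for some $j>i$, at least $D^{j-i}$ descendants of $v$ of depth $j$ lie in $G$;
\item[(3)] $F_\tau(v)\in B_\tau\cup F_\tau(G)$ for at least $2\eta s$ seeds $\tau$.
\end{enumerate}
While an eligible vertex exists, add one of least depth to $G$. A subscript $i$ will denote the part of a set at depth $i$. When a vertex is added, none of its proper ancestors satisfies~(2). Hence every $G_i$ stays sparse.

Suppose that $a_i$ vertices of $G_i$ were added because of (1) or (2), and the other $b_i$ because of (3). Counting new images as they appear and applying Lemma~\ref{lem:sparse},
\[
(1-\eta)(a_i+b_i)\le\E_\tau|F_\tau(G_i)\cup B_{\tau,i}|\le\E_\tau|B_{\tau,i}|+a_i+(1-2\eta)b_i .
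\]
Thus $b_i\le a_i+\E_\tau|B_{\tau,i}|/\eta$. Vertices of the same depth have disjoint sets of descendants, so $a_iD^{-i}\le\|V_i\|+\|G_{>i}\|$. Together these give
\[
\|G_{\ge i}\|\le3\|G_{>i}\|+2\|V_i\|+\E_\tau\|B_{\tau,i}\|/\eta ,
\]
and hence $\|G\|\le3^J(2+1/\eta)\delta\le\Delta\delta$. Let $\cC$ consist of the members of $G$ with no proper prefix in $G$. Then (i) holds.

Call $\tau$ \emph{bad} for $u\in\cC$ if a proper prefix of $F_\tau(u)$ lies in $B_\tau\cup F_\tau(G)$. Such a prefix is the image of a proper ancestor of $u$. These ancestors have no prefix in $G$, so they all fail (3), and at most $2J\eta s$ seeds are bad for $u$. Join $u$ to the pair $(\tau,F_\tau(u))$ for every seed that is not bad for $u$. By Lemma~\ref{lem:sparse} at each depth, every $X\subseteq\cC$ has at least $(1-\eta-2J\eta)s|X|$ neighbors. Hall's theorem now assigns $(1-3J\eta)s$ neighbors to each $u$, with no neighbor assigned twice. (The number $\eta s$ is an integer.) Let $\Gamma(u)$ be the seeds of the pairs assigned to $u$. The assignment excludes equal images, and the removal of bad seeds excludes proper prefixes. This proves (ii) and (iii).
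\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:charge}]
Every set weighs at least $\beta^h=q^{-o(1)}$. If $|A|>k^2\sqrt q$, then $w(A)\ge kNd$ and we are done. Assume that $|A|\le k^2\sqrt q$.

A word is \emph{false at $p$} in stream $\sigma$ if it agrees with $x^\sigma$ in its first $p$ positions and differs at position $p+1$. A window is \emph{false} if it is false at its base. Split the rounds into \emph{blocks} according to $p_h(t)$. For a block $I$, let $A_I$ consist of the window sets in $A$ whose windows are current at some round of $I$. The collections $A_I$ are disjoint. We claim that
\begin{equation}\label{eq:block}
\sum_{t\in I}\min\bigl\{k,\Phi_A\bigl(Y_t^{1-z_{t+1}}\bigr)\bigr\}\le w(A_I)+\beta^h\sum_v|K_A(v)|,
\end{equation}
where $v$ ranges over the owned false windows of level $h$ that are current in $I$. If $|A_I|>kq^{1/4}$, then $w(A_I)\ge k2^hd\ge k|I|$ and the claim holds. So assume that $|A_I|\le kq^{1/4}$.

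\emph{Grouping the false windows.} Put $\delta_\ell=2q^{-1/4}\Delta^{h-\ell}$, which is less than $1$. For each stream $\sigma$ of level $\ell$, and each base $p$ of that level that is current in $I$, we construct an antichain $\cC_{\sigma,p}$ such that:
\begin{itemize}
\item its words are false at $p$ and have length at most $p+J+1$;
\item it contains a prefix of every owned false window of $\sigma$ with base $p$;
\item $\sum_{u\in\cC_{\sigma,p}}D^{p-|u|}\le\delta_\ell$.
\end{itemize}
At level $h$, take the owned false windows themselves. The last condition holds since $D^J=k\sqrt q$.

Now let $\sigma$ have level $\ell<h$, and fix a base $p'$ of level $\ell+1$ that is current in $I$. We treat the bases $p\in\psi^{-1}(p')=\{\phi(p'),\dots,\phi(p'+1)-1\}$ together. Form the tree $T$ with root $y=x^\sigma_{\le\phi(p')}$, and let $u^*=x^\sigma_{\le\phi(p'+1)}$ be the true vertex of depth $1$. Let $V$ consist of $u^*$ and the prefixes of length $\phi(p'+J)$ of the owned false windows of $\sigma$ with these bases. Then
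\[
\|V\|\le1/D+|A_I|D^{-J}\le\delta_{\ell+1}.
\]
Apply Lemma~\ref{lem:private} with $B_\tau=\cC_{\sigma\tau,p'}$. The resulting antichain has $\|\cC\|\le\delta_\ell<1$, so it does not contain the root, and hence it contains $u^*$. Every other $u\in\cC$ is then false at a unique $p\in\psi^{-1}(p')$, and we put it in $\cC_{\sigma,p}$. If $u$ has depth $i$, then $i\le|u|-p\le J+1$. The three conditions follow.

\emph{Building certificates.} For $u\in\cC_{\sigma,p}$, let $O(u)$ be the set of owned windows of $\sigma$ with base $p$ that extend $u$, and write $\Phi(u)=\Phi_A(O(u))$. Suppose that $\ell<h$, and keep the notation of the previous step. There are at least $(1-6J\eta)s\ge s/\gamma$ seeds $\tau\in\Gamma(u)\cap\Gamma(u^*)$. Fix one of them. By (iii), $F_\tau(u)$ does not extend $F_\tau(u^*)=x^{\sigma\tau}_{\le p'+1}$, so it is false at $p'$.

Consider an owned window of $\sigma\tau$ whose label is $F_\tau(v)$ for some $v\in O(u)$. It has base $p'$ and extends $F_\tau(u)$, so it is false and has a prefix $u'\in\cC_{\sigma\tau,p'}$. By (ii), $u'$ extends $F_\tau(u)$. We thus obtain a certificate for $O(u)$ by using the seed $\tau$ for all of $O(u)$ and adding certificates for these $u'$. That is,
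\[
\Phi(u)\le\gamma^\ell|O(u)|+\sum_{\substack{u'\in\cC_{\sigma\tau,p'}\\u'\text{ extends }F_\tau(u)}}\Phi(u').
\]
Average over these seeds and sum over $u$ and $p'$. By (iii), each pair $(\tau,u')$ appears for at most one $u$. Let $\Psi_\sigma=\sum_p\sum_{u\in\cC_{\sigma,p}}\Phi(u)$, and let $n_\sigma$ be the number of sets of stream $\sigma$ in $A_I$. We have shown that
\[
\Psi_\sigma\le\gamma^\ell n_\sigma+\frac\gamma s\sum_{\tau\in\Sigma}\Psi_{\sigma\tau}.
\]
At level $h$ we have $\Phi(v)=\gamma^h|K_A(v)|$. Since $\beta=\gamma^2/s$, unrolling the recursion bounds $\Psi_\emptyset$ by the right side of \eqref{eq:block}.

For a base $p$ of level $0$, the $d$ sets $Y_t^{1-z_{t+1}}$ with $p_0(t)=p$ are disjoint sets of false windows. Membership in them depends only on the symbol at position $p+1$, which every $u\in\cC_{\emptyset,p}$ specifies. By subadditivity, the left side of \eqref{eq:block} is at most $\Psi_\emptyset$. This proves the claim.

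\emph{Counting colors.} Fix a stream $\sigma$ of level $h$. Suppose that $A$ contains $a$ of its color sets and owns $c\ge1$ of its false windows, over all bases. The vertices of the $c$ bushes $K_A(v)$ have distinct keys. Indeed, the key and $x^\sigma$ determine the word, and its first disagreement with $x^\sigma$ determines the base and the root.

Let $r=2a+4Jc$, so that $r\le4J|A|\le k^2q$. If the bushes had at least $r$ vertices in total, we could prune them to exactly $r$. Lemma~\ref{lem:objects}(b) would then give them at least $r/2>a+c$ colors. This is impossible, since only the roots can have colors outside $A$. Hence $\sum_v|K_A(v)|\le2a+4Jc$. Summing \eqref{eq:block} over the blocks now gives the bound $(1+4J)\,w(A)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:inner}]
Let $A$ be the algorithm's final collection. Consider a window set of level $\ell$, and condition on the history up to the first round in which it is both bought and current. To be live $j2^\ell$ or more rounds later, its tag must match at least $j$ fresh bits. So it is bought and live for at most $2^{\ell+1}$ rounds in expectation. As $2\rho=\beta$,
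\[
\sum_t\E M_t\le2\,\E w(A).
\]
Both values $\Phi_{A_t}(Y_t^b)$ are determined by $z_1,\dots,z_t$, and $z_{t+1}$ is independent of these bits. Subadditivity and monotonicity give
\[
\E\min\{k,\Phi_{A_t}(Y_t)\}\le\sum_{b\in\{0,1\}}\E\min\{k,\Phi_{A_t}(Y_t^b)\}\le2\,\E\min\bigl\{k,\Phi_A\bigl(Y_t^{1-z_{t+1}}\bigr)\bigr\}.
\]
By Lemmas~\ref{lem:force} and~\ref{lem:charge},
\[
kNd\le\sum_t\E\bigl[M_t+\min\{k,\Phi_{A_t}(Y_t)\}\bigr]=O(\E w(A)).
\]
With Observation~\ref{obs:opt}, this gives the ratio $\Omega(kd)=\Omega(k\log k)$ for the weighted instance.

To remove the weights, divide them by $\beta^h$ and round them up to powers of two, losing a factor of at most $2$. Call the results $w_S$, and let $W=q^{o(1)}$ be the largest. Replace each set $S$ by unit-cost sets $(S,j)$ for $0\le j<w_S$. Replace each request $e$ by requests $(e,i)$ for $0\le i<W$, where $(e,i)$ belongs to $(S,i\bmod w_S)$ for each $S\ni e$. Buying all copies turns a weighted cover into a cover of the same cost. Conversely, an algorithm for the new instance gives, for each $i$, a weighted algorithm that buys $S$ when $(S,i\bmod w_S)$ is bought. The average cost of these $W$ algorithms is exactly the number of sets bought. So the ratio is still $\Omega(k\log k)$. The new instance has $2^{O(k)}$ elements and at most $k^2q^{12}\le k^{2+\eps}$ sets.
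\end{proof}

It remains to supply the three objects.

\begin{proof}[Proof of Lemma~\ref{lem:objects}]
(a) Choose the functions uniformly at random. Fix $X$ of size $r\le D$, and expose its $s_0r$ hash values in turn. Each repeats an earlier value of the same function with conditional probability at most $D/q=q^{-1/(2J)}$. Failure requires at least $\eta s_0r/J=2J(J+2)r$ repeats, so it has probability at most $2^{s_0r}q^{-(J+2)r}$. There are at most $q^{(J+1)r}$ choices of $X$, and $\sum_{r\ge1}(2^{s_0}/q)^r<1$.

(b) Color the keys independently and uniformly. By the same argument, a fixed set of $r\le k^2q$ keys receives fewer than $r/2$ colors with probability at most $2^rq^{-5r}$. By \eqref{eq:types}, at most $q^{4r}$ sets of $r$ keys need to be considered, and $\sum_{r\ge1}(2/q)^r<1$.

(c) Put each $(\sigma,y)$ in $\Lambda$ independently with probability $\rho^{|\sigma|}$. Since $1-a\ge4^{-a}$ for $0\le a\le1/2$, a given pair $(P,Q)$ is served with probability at least $\rho^{4Jk}4^{-k}=2^{-O(k)}$. There are at most $3^{|\mathcal N|}$ pairs, and $|\mathcal N|=k^{O(1)}$. So $2^{O(k)}$ independent samples serve all pairs with positive probability.
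\end{proof}

\section{Amplification with a Small Universe}\label{sec:amplify}

The following lemma is a variant of the binary tree product of \cite[Lemma 4.1]{Lev26}, which is in turn related to a construction in \cite{Kor04}. The only change is that an element remembers just the last few steps of the outer path.

\begin{lemma}\label{lem:amplify}
Suppose that a set system with $m^{\mathrm{in}}$ sets and $n^{\mathrm{in}}$ elements has a request distribution with $|\OPT|\le L$ always, and $\E|\ALG|\ge B$ for every deterministic algorithm. Then for every $r\ge1$ there is a set system with $2^{r-1}(m^{\mathrm{in}})^r$ sets and at most $r^2n^{\mathrm{in}}$ elements, with a distribution that requests at most $rn^{\mathrm{in}}$ elements and satisfies $|\OPT|\le L$ and $\E|\ALG|\ge rB/4$.
\end{lemma}

\subsection{The Construction}

A set is a tuple $(S_1,\dots,S_r,b)$, where each $S_i$ is an inner set and $b\in\{0,1\}^{r-1}$. Let $\lambda=\lfloor\log r\rfloor$, and let $b[i]$ denote the bits $b_j$ with $\max\{1,i-\lambda\}\le j<i$. The set $(S_1,\dots,S_r,b)$ consists of the elements $(i,e,b[i])$ for $i\in[r]$ and $e\in S_i$. There are at most $r2^\lambda n^{\mathrm{in}}\le r^2n^{\mathrm{in}}$ elements.

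The adversary draws a uniform $b^*\in\{0,1\}^{r-1}$ and $r$ independent inner sequences. In phase $i$ it requests $(i,e,b^*[i])$ for each $e$ in the $i$th sequence, in order.

\subsection{The Analysis}

\begin{proof}[Proof of Lemma~\ref{lem:amplify}]
Let $S_i^1,\dots,S_i^L$ cover the $i$th inner sequence. Then the $L$ sets $(S_1^j,\dots,S_r^j,b^*)$ cover every request.

Call a set \emph{useful} in phase $i$ if $b[i]=b^*[i]$. Condition on $b^*$ and the earlier phases. The $i$th coordinates of the algorithm's useful sets then form an online solution to a fresh inner sequence. So the algorithm holds at least $B$ useful sets at the end of phase $i$, in expectation.

A set bought in phase $i$ is chosen independently of the bits $b^*_j$ with $j\ge i$. It is therefore useful in phase $i'\ge i$ with probability at most $2^{-\min\{\lambda,i'-i\}}$. These probabilities sum to at most $2+r2^{-\lambda}\le4$. Hence $rB\le4\,\E|\ALG|$.
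\end{proof}

\section{Proof of Theorem~\ref{thm:upper}}\label{sec:upper}

Put $f(a)=a\log(2+m/a^2)$. For $1\le a\le b$,
\begin{equation}\label{eq:f}
f(a)\le a\log(2+m/b^2)+2a\log(b/a)\le3f(b).
\end{equation}
We may assume that the algorithm is given $L\ge|\OPT|$, and compare its cost with $L$. Indeed, it can maintain the least power of two $L$ that bounds the optimum so far, and restart whenever $L$ changes. The restarts depend only on the input, and the values of $L$ sum to at most $4|\OPT|$.

Korman \cite{Kor04} obtained cost $O(L^2\log(m/L))$. The next lemma replaces $m/L$ by $m/L^2$. We use Harris's inequality \cite{Har60}: under a product measure on subsets of a finite set, conditioning on a decreasing event cannot raise the probability of an increasing event.

\begin{lemma}\label{lem:small}
Given $L\ge|\OPT|$, there is an algorithm with expected cost $O(Lf(L))$.
\end{lemma}
\begin{proof}
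Let $\cU_t$ be the family of collections that contain a cover of the first $t$ requests by at most $L$ sets. It is an increasing event, and $\cU_{t+1}\subseteq\cU_t$. Let $\theta=\min\{1,L^2/m\}$. For $i\ge1$, let $\mu_i$ be the measure that includes each set independently with probability $\theta_i=2^{-i}\theta$. Then $\mu_i(\cU_t)\ge\theta_i^L$ at all times.

An \emph{$i$-epoch} is a maximal interval of time on which $\lfloor\log(1/\mu_j(\cU_t))\rfloor$ is constant for every $j\le i$. There are at most $1+iL\log(1/\theta_i)$ of these, and each lies inside one $j$-epoch for every $j<i$. The epochs depend only on the input.

For each $i$, the algorithm draws $W_i\sim\mu_i$ once. When an $i$-epoch begins, at time $t$, it draws $X$ from $\mu_i$ conditioned on $\cU_t$. It lets $C_i$ be the first cover of size at most $L$ inside $X$, in a fixed order on collections. All draws are independent. To serve a request, it finds the least $i$ such that $W_i\cup C_i$ covers the request, and buys $W_i\cup C_i$.

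Say that an $i$-epoch $[t,t']$ \emph{succeeds} if $W_i\cup C_i\in\cU_{t'}$. In that case $W_i\cup C_i$ covers all requests of the epoch. Given $C_i$, the rest of $X$ follows the product measure conditioned on the event that $X$ contains no earlier cover. This event is decreasing, so Harris's inequality gives
\[
\Pr[W_i\cup C_i\in\cU_{t'}]\ge\Pr[X\in\cU_{t'}]=\frac{\mu_i(\cU_{t'})}{\mu_i(\cU_t)}\ge\frac12 .
\]
Successes for different $i$ are independent, so each search ends almost surely. The cover of an $i$-epoch is bought only if the $i-1$ epochs enclosing it all fail, which has probability at most $2^{1-i}$. The expected cost is at most
\[
\sum_{i\ge1}\theta_im+\sum_{i\ge1}2^{1-i}L\bigl(1+iL\log(2^i/\theta)\bigr)=O\bigl(L^2\log(2/\theta)\bigr)=O(Lf(L)).\qedhere
\]
\end{proof}

For large $L$ we use the usual multiplicative updates and randomized rounding \cite{AAABN09,BN09}, with adjusted parameters.

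\begin{lemma}\label{lem:large}
Given $L\ge|\OPT|$ with $L\ge\kappa\ge1$, there is an algorithm with expected cost $O(Lf(\kappa))$.
\end{lemma}
\begin{proof}
In the known-instance model, first buy sets greedily for as long as some set covers at least $n/\log m$ new elements of the universe. This costs at most $\log m$. Afterwards each optimal set has fewer than $n/\log m$ uncovered elements, so at most $Ln/\log m$ requests still need to be served. In either model, the number $n'$ of requests that need to be served satisfies $n'2^{-\kappa}\le L\log m$.

Give each set $S$ a value $y_S$, initially $\theta=\min\{1,\kappa^2/m\}$, and an independent uniform threshold in $[0,1]$. Buy $S$ once $y_S$ reaches its threshold. When $e$ is requested, repeatedly double the values of all sets containing $e$, until one of them is at least $1$ or their sum is at least $\kappa$. If $e$ is still uncovered, which has probability at most $2^{-\kappa}$, buy any set containing it.

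Each doubling adds less than $\kappa$ to $\sum_Sy_S$, and doubles the value of an optimal set whose value was below $1$. So there are at most $L\log(2/\theta)$ doublings. The expected cost is at most
\[
\log m+\kappa^2+\kappa L\log(2/\theta)+L\log m .
\]
This is $O(Lf(\kappa))$, because $\kappa\le L$ and $\log m\le f(1)\le3f(\kappa)$.
\end{proof}

To obtain the ratio $O(f(\kappa))$, use Lemma~\ref{lem:small} and \eqref{eq:f} when $L\le\kappa$, and Lemma~\ref{lem:large} otherwise. To obtain $O(\sqrt m)$, use Lemma~\ref{lem:small} when $L\le\sqrt m$, where $f(L)\le3f(\sqrt m)=O(\sqrt m)$. When $L>\sqrt m$, buy all $m\le L\sqrt m$ sets. This proves Theorem~\ref{thm:upper}.

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

Define $\alpha$ and $\kappa$ as in Theorem~\ref{thm:upper}. The hypotheses give $\kappa\ge1$, and we must show that the ratio is $\Theta(\kappa\log m)$. The upper bound follows from Theorem~\ref{thm:upper}. For the lower bound, take $C$ from Lemma~\ref{lem:inner} and set
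\[
k=\left\lfloor\frac{\kappa-1}{C}\right\rfloor\le\log n .
\]
The instance of Lemma~\ref{lem:amplify} can be padded to the parameters $m$ and $n$ provided that $2^{r-1}(m^{\mathrm{in}})^r\le m$ and $r^\alpha n^{\mathrm{in}}\le n$.

\emph{Case 1: $k\ge C$.} Use the instance of Lemma~\ref{lem:inner}, padded to $m^{\mathrm{in}}=\lfloor k^{2+\eps}\rfloor$ sets. Then $2\le m^{\mathrm{in}}\le m$. Choose
\[
r=\left\lfloor\frac{\log(2m)}{\log(2m^{\mathrm{in}})}\right\rfloor ,
\]
so that $1\le r\le\log m$ and $r=\Omega(\log m/\log k)$. We have
\[
2^{r-1}(m^{\mathrm{in}})^r\le m,\qquad r^\alpha n^{\mathrm{in}}\le2^{\kappa-1}\log^\alpha m=n .
\]
The ratio of the amplified instance is at least $rk\log k/(4C)=\Omega(\kappa\log m)$.

\emph{Case 2: $k<C$.} Now $\kappa$ is bounded in terms of $\eps$. Use the inner instance with one set and one element, and choose $r=\lfloor\log m\rfloor$. Then $2^{r-1}\le m$ and $r^\alpha\le n$, and the ratio is at least $r/4=\Omega(\kappa\log m)$.

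In both cases we have a distribution on which $|\OPT|\le L$ always and every deterministic algorithm has expected cost $\Omega(L\kappa\log m)$. Averaging over the coins of a randomized algorithm gives a fixed request sequence on which it pays this much in expectation. This completes the proof.

\section{AI Disclosure}

The results and text of this paper were produced by Claude, an AI model, starting from \cite{Lev26}. The proofs have not been refereed or formally verified.

\end{document}
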